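\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\def\R{\mathbb{R}}
\def\e{\epsilon}
\def\F{\mathcal{F}}
\def\D{\mathcal{D}}
\def\cL{\mathcal{L}}
\def\cQ{\mathcal{Q}}
\def\cS{\mathcal{S}}
\def\cB{\mathcal{B}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{remark}[theorem]{Remark}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}
\title{The Patlak-Keller-Segel model with degenerate diffusion:\\ convergence to equilibrium without radial symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the long time behavior of the Patlak-Keller-Segel equation with diffusion $\Delta\rho^m$ in $\R^d$, $d\geq3$. For $m\geq d/2$, every solution with bounded initial data of finite second moment approaches the stationary solution of the same mass, up to translations. No symmetry or smallness is assumed. For $m>d/2$ we identify the translation and obtain a rate. If $d=3$, $m>3/2$ and the data is compactly supported, the support stays bounded and the convergence is exponential. The main tool is a virial inequality in which dense clusters are replaced by point masses.
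\end{abstract}

\section{Introduction}
We consider the Patlak-Keller-Segel (PKS) equation
\begin{equation}\label{pde}
\rho_t=\Delta\rho^m-\nabla\cdot(\rho\nabla u),\qquad u=\frac{1}{(d-2)\sigma_d}\,|x|^{2-d}*\rho,\qquad\hbox{in }\R^d\times[0,\infty),
\end{equation}
where $d\geq3$ and $\sigma_d$ is the area of the unit sphere. The initial data is always assumed to satisfy
$$
0\leq\rho_0\in L^1(\R^d;(1+|x|^2)dx)\cap L^\infty(\R^d),\qquad A:=\int\rho_0>0,\qquad x_0:=\frac1A\int x\rho_0 .
$$
The equation dissipates the free energy
$$
\F(\rho)=\frac1{m-1}\int\rho^m-\frac12\int\rho u .
$$
We work in the subcritical regime $m>2-2/d$. There solutions are global and bounded (\cite{su}, \cite{brb}), and for each mass $A$ there is exactly one radial stationary solution $\rho_A$, which minimizes $\F$ (\cite{ly}). The natural conjecture is that every solution converges to $\rho_A(\cdot-x_0)$.

Kim and Yao \cite{ky} proved this for radial, compactly supported data. Using a comparison principle for the mass in balls, they showed that the support stays bounded and that the convergence is exponential. They left the non-radial case open. Carrillo, Hittmeir, Volzone and Yao \cite{chvy} then proved that all stationary solutions are radial, and established convergence of non-radial solutions in dimension two. They point out that for $d\geq3$ they cannot prevent mass from escaping to infinity. Carlen, Lewin, Lieb and Seiringer \cite{clls} proved quantitative stability of the minimizer for $m\le2$, and note that it is not known whether the flow approaches it. For potentials that are bounded at infinity, Shu obtained confinement of mass in dimension one \cite{sh1} and for radial solutions in dimension two \cite{sh2}. Deng \cite{de} recently proved exponential convergence in dimension one for smooth potentials that grow at infinity. We know of no earlier convergence theorem for general non-radial solutions of \eqref{pde}.

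The difficulty is visible in the evolution of the second moment $M_2=\int|x|^2\rho$:
$$
\frac{d}{dt}M_2=2d\int\rho^m-(d-2)\int\rho u .
$$
If $\rho$ consists of nearly stationary clusters at mutual distance $R$, both terms on the right have order one, while the attraction between clusters has order $R^{2-d}$. To see this attraction one must cancel the internal forces of every cluster, and the clusters can have any number, size and shape.

\subsection{Summary of results}
Our first result holds in all dimensions. Note that $d/2>2-2/d$.

\begin{theorem}[Asymptotic behavior of general solutions]\label{thm1}
Let $d\geq3$ and let $\rho$ be the solution of \eqref{pde} with initial data $\rho_0$.
\begin{itemize}
\item[(a)] If $m\geq d/2$, then $\F(\rho(\cdot,t))\to\F(\rho_A)$ as $t\to\infty$, and
$$
\inf_{y\in\R^d}\|\rho(\cdot,t)-\rho_A(\cdot-y)\|_{L^1\cap L^\infty}\to0 \qquad\hbox{(Section \ref{sec:conv})}.
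$$
\item[(b)] If $m>d/2$, then $M_2$ is bounded in time, $\rho(\cdot,t)\to\rho_A(\cdot-x_0)$ uniformly, and
$$
\F(\rho(\cdot,t))-\F(\rho_A)\leq Ct^{-2/d},\qquad\|\rho(\cdot,t)-\rho_A(\cdot-x_0)\|_{L^1}\leq Ct^{-1/d},
$$
where $C$ depends on $d,m,\rho_0$ (Section \ref{sec:rate}).
\end{itemize}
\end{theorem}

In dimension three we remove the radial symmetry from both conclusions of \cite[Theorem 1.4]{ky}. The range of exponents includes $m=5/3$ and $m=2$.

\begin{theorem}[Exponential convergence in dimension three]\label{thm2}
Let $d=3$, $m>3/2$, and let $\rho_0$ be compactly supported. Then
\begin{itemize}
\item[(a)] the support of $\rho(\cdot,t)$ stays in a fixed ball for all $t\geq0$;
\item[(b)] $\rho(\cdot,t)$ converges to $\rho_A(\cdot-x_0)$ exponentially fast in $L^1\cap L^\infty$, and in the $q$-Wasserstein distance for every $1\le q<\infty$.
\end{itemize}
\end{theorem}

Near equilibrium no restriction on $d$ or $m$ is needed.

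\begin{theorem}[Non-radial stability in the whole subcritical regime]\label{thm3}
Let $d\geq3$, $m>2-2/d$ and $A,K>0$. There is $\eta_0>0$ such that (a) and (b) of Theorem \ref{thm2} hold whenever $\rho_0$ has mass $A$, is supported in $B_K$, is bounded by $K$, and satisfies $\F(\rho_0)\leq\F(\rho_A)+\eta_0$.
\end{theorem}

Theorems \ref{thm2} and \ref{thm3} are proved in Section \ref{sec:compact}. These results do not settle the whole conjecture. For large non-radial data the range $2-2/d<m<d/2$ remains open (see Remark \ref{rem}), as does the boundedness of the support when $d\geq4$. We also do not treat the regularized potentials of \cite{ky}.

The main new ingredient is Proposition \ref{virial}. We subtract from $M_2$ the internal variances of the clusters, which are selected by a least squares quantization problem in the spirit of \cite{ll}. The derivative of the resulting functional is compared with a rigid motion of the chords of the level sets of $\rho$, against which the pressure does no work. This motion is a variant of continuous Steiner symmetrization \cite{br}. Its monotone effect on the interaction energy is the key idea of \cite{chvy}, and it was used for confinement problems in \cite{sh1}, \cite{sh2}. What is new here is that the difference between the two motions is controlled by the attraction itself (Lemma \ref{mismatch}).

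\section{Known properties of solutions}
In this section we fix notation and state the results that we quote. We write $\rho(E)=\int_E\rho$, and $\rho(t)$ for $\rho(\cdot,t)$. The pressure, the velocity (on $\{\rho>0\}$), the dissipation and the excess energy are
$$
p(\rho)=\frac m{m-1}\rho^{m-1},\qquad v=\nabla u-\frac{\nabla\rho^m}{\rho},\qquad\D=\int\rho|v|^2,\qquad\eta=\F(\rho)-\F(\rho_A).
$$
Thus \eqref{pde} reads $\rho_t+\nabla\cdot(\rho v)=0$. Let $m>2-2/d$.

\begin{itemize}
\item[(P1)] (\cite{brb}, \cite{su}) There is a unique global weak solution. It is continuous in time with values in $L^1$, and bounded in terms of $d,m,A,\|\rho_0\|_\infty$. Mass and center of mass are conserved, $M_2$ is finite, $\nabla\rho^m$ is square integrable on $\R^d\times[0,T]$ for each $T$, and
$$
\F(\rho(t_2))+\int_{t_1}^{t_2}\D\,dt\leq\F(\rho(t_1))\qquad\hbox{for }0\le t_1<t_2 .
$$
\item[(P2)] (\cite[Theorem 4.1]{kz}) If $f$ is a weak solution of $f_t=\Delta f^m-\nabla\cdot(fb)$ in $B_1\times(-1,0]$ with $0\leq f\leq K$ and $|b|\leq K$, then $f$ is H\"older continuous in $B_{1/2}\times(-\frac14,0]$, with exponent and norm depending only on $d,m,K$. Since $\nabla u$ is bounded, $\rho$ is continuous for $t>0$ and uniformly H\"older continuous for $t\geq1$.
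\item[(P3)] (\cite[Theorem 3.1]{ky}) If $\rho(t)$ is supported in $B_R$ and $0<\tau<1$, then $\rho(t+\tau)$ is supported in $B_{R+C\tau^{1/2}}$, with $C$ depending on $d,m,A,\|\rho_0\|_\infty$.
\item[(P4)] (\cite{ly}, \cite[Section 2]{ky}, \cite[Theorem 2.2]{chvy}) If $0\le\rho\in L^1\cap L^\infty$ has mass $a>0$, $\rho^m\in H^1_{loc}$ and $\nabla\rho^m=\rho\nabla u$, then $\rho$ is a translate of $\rho_a$. The function $\rho_a$ is radially decreasing and supported in a ball of radius $R_a$. Its potential satisfies $p(\rho_a)=(u_a-k_a)_+$ for a constant $k_a>0$. Up to translations it is the only minimizer of $\F$ with mass $a$. By scaling, $\F(\rho_a)$ is continuous in $a$.
\item[(P5)] (\cite{li}) Minimizing sequences for $\F$ with mass $A$ are precompact in $L^1$ up to translations. Hence, among densities of mass $A$ with a given H\"older bound, $\inf_y\|\rho-\rho_A(\cdot-y)\|_{L^1\cap L^\infty}\to0$ as $\eta\to0$.
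\end{itemize}

We call a density $\rho\geq0$ of mass $A$ \emph{admissible} if it is continuous, tends to zero at infinity, and satisfies $M_2<\infty$, $\rho^m\in H^1$ and $\D<\infty$. By (P1) and (P2), $\rho(t)$ is admissible for almost every $t$.

\section{A modified virial inequality}\label{sec:virial}
In this section we fix a height $h>0$, which separates dense regions from dilute ones. In the first two subsections $\rho$ is a fixed admissible density. The constants $c,C>0$ depend only on $d$ unless stated otherwise.

\subsection{Rigid motion of chords}
Let $\mu$ be Lebesgue measure on the subgraph $\{(x,s):0<s<\rho(x)\}$, whose points we denote by $X=(x,s)$ and $Y=(y,s')$. Let $de$ be the uniform probability measure on the unit sphere. If $\rho(x)>h$, the \emph{chord} $I_e(X)$ is the component containing $x$ of the set
$$
\{\rho>\max(s,h)\}\cap(x+\R e).
$$
If $\rho(x)\leq h$ we put $I_e(X)=\{x\}$. Let $\ell_e(X)$ be the length of the chord, and $\xi_e(X)$ the scalar product of its midpoint with $e$. For fixed $e$ the sets $I_e(X)\times\{s\}$ partition the subgraph. So an integral with respect to $\mu$ is unchanged if the integrand is averaged over each of them.

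The chord contains a segment of length $\ell_e/2$ starting from $x$ in the direction $e$ or $-e$. Integration in polar coordinates therefore gives, for all $L>0$,
\begin{equation}\label{chord}
\int_{\{\ell_e(X)\geq L\}}de\leq\frac C{L^d}\big|\{\rho>h\}\cap B_L(x)\big|,\qquad
\int_{\{\ell_e(X)\geq4L\}}\ell_e(X)^2\,de\leq\frac Ch\int_{|y-x|\geq L}\frac{\rho(y)\,dy}{|x-y|^{d-2}} .
\end{equation}
Letting $L\to0$ in the second bound, we see that $\ell_e$ and $\xi_e$ belong to $L^2(d\mu\,de)$. Define
$$
\cS=\int\!\!\iint\frac{(\xi_e(X)-\xi_e(Y))^2}{(|x-y|+\ell_e(X)+\ell_e(Y))^d}\,d\mu(X)\,d\mu(Y)\,de .
$$

\begin{lemma}\label{steiner}
We have $\displaystyle\iint(v\cdot e)\,\xi_e\,d\mu\,de\leq\int\min(\rho,h)^m\,dx-\frac{\cS}{2\sigma_d}$.
\end{lemma}

\begin{proof}
1. Fix $e$ with $\xi_e\in L^2(\mu)$, and write $v\cdot e=\partial_eu-\partial_ep(\rho)$. On almost every line parallel to $e$, the function $p(\rho)$ is absolutely continuous along each nontrivial chord and takes the same value at its two ends. Since $\xi_e$ is constant on the chord, the set $\{\rho>h\}$ does not contribute to the pressure term. Thus
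$$
-\int\partial_ep(\rho)\,\xi_e\,d\mu=-\int(x\cdot e)\,\partial_e\min(\rho,h)^m\,dx=\int\min(\rho,h)^m\,dx .
$$

2. By symmetrization,
$$
\int\partial_eu\;\xi_e\,d\mu=-\frac1{2\sigma_d}\iint(\xi_e(X)-\xi_e(Y))\frac{(x-y)\cdot e}{|x-y|^d}\,d\mu\,d\mu .
$$
We average the last fraction over the chords of $X$ and $Y$. Let $b>0$ be the distance between their lines, and assume by symmetry that $\delta=\xi_e(X)-\xi_e(Y)>0$. The average is the expectation of $k(\delta+\zeta)$, where $k(r)=r(b^2+r^2)^{-d/2}$ and $\zeta$ is the sum of two independent centered uniform variables. The law of $\zeta$ is symmetric and unimodal, so it is a mixture of uniform laws on intervals $[-a,a]$ with $a\geq0$. Any two points of the two chords are within distance $\Lambda=|x-y|+\ell_e(X)+\ell_e(Y)$. As $k$ is odd,
$$
\frac1{2a}\int_{\delta-a}^{\delta+a}k(r)\,dr=\frac1{2a}\int_{|\delta-a|}^{\delta+a}k(r)\,dr\geq\frac1{2a\Lambda^d}\int_{|\delta-a|}^{\delta+a}r\,dr=\frac\delta{\Lambda^d},
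$$
and $k(\delta)\geq\delta/\Lambda^d$ when $a=0$. Integrating in $X$, $Y$ and $e$ finishes the proof.
\end{proof}

Next we show that $\cS$ controls the attraction between points that are not surrounded by a dense region.

\begin{lemma}\label{resolved}
There is $\theta=\theta(d)>0$ such that
$$
\cS\geq c\iint_{E_h}\frac{\rho(x)\rho(y)}{|x-y|^{d-2}},\qquad\hbox{where }E_h=\Big\{(x,y):\big|\{\rho>h\}\cap B_{2|x-y|}(x)\big|\leq\theta|x-y|^d\Big\}.
$$
\end{lemma}

\begin{proof}
Let $(x,y)\in E_h$ and $L=|x-y|$. The directions with $|(x-y)\cdot e|\geq L/2$ have measure $c$. By \eqref{chord}, those with $\ell_e(X)\geq L/4$ or $\ell_e(Y)\geq L/4$ have measure at most $C\theta$. If $\theta$ is small, a set of measure $c/2$ remains. On it $|\xi_e(X)-\xi_e(Y)|\geq L/4$, so the integrand of $\cS$ is at least $cL^{2-d}$.
\end{proof}

\subsection{Replacing clusters by point masses}
Let $\kappa=\kappa_0h$, where the small constant $\kappa_0=\kappa_0(d)$ is fixed in Lemma \ref{mismatch}. To a countable family of balls $B_{r_i}(z_i)$ we associate
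$$
q_i(x)=r_i^2-|x-z_i|^2,\qquad\psi=\max\big(0,\sup_iq_i\big),\qquad\Omega_i=\{q_i>0,\ q_i>q_j\hbox{ for all }j\neq i\}.
$$
We call $\Omega_i\subset B_{r_i}(z_i)$ a \emph{cell}. Taking the supremum over all families, we define
\begin{equation}\label{Q}
\cQ_h(\rho)=\sup\Big\{\int\psi\rho-\frac{2\kappa}{d+2}\sum_ir_i^{d+2}\Big\},\qquad
\cL_h=M_2+\cQ_h-\frac d{d+2}\kappa^{-2/d}A^{1+2/d}.
\end{equation}
The following elementary lemma is proved in the appendix.

\begin{lemma}\label{cells}
The supremum in \eqref{Q} is attained. For a maximizing family of nonempty balls, $z_i$ is the barycenter of $\rho$ on $\Omega_i$, and
\begin{equation}\label{opt}
\rho(\Omega_i)=\kappa r_i^d,\qquad|z_i-z_j|^2\geq\frac2{d+2}\max(r_i,r_j)^2\quad\hbox{for }i\neq j .
\end{equation}
Moreover $\cL_h$ is nondecreasing in $h$ and $0\leq\cL_h\leq M_2$. For every $y\in\R^d$ and every Borel set $E$,
\begin{equation}\label{LM}
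M_2\leq\cL_h+\int_E|x-y|^2\rho+C(d,A)\,h^{-2/d}\rho(\R^d\setminus E).
\end{equation}
\end{lemma}

We fix a maximizing family. Let $Z(x)=z_i$ on $\Omega_i$, and $Z(x)=x$ outside the cells. Then
\begin{equation}\label{Z}
\nabla(|x|^2+\psi)=2Z\quad\hbox{almost everywhere}.
\end{equation}
For a small $\e=\e(d)>0$, define
$$
R(x)=\sup\{L\geq0:\rho(B_L(x))\geq\kappa L^d\},\qquad g(x)=\int_{|y-x|\geq\e R(x)}\frac{\rho(y)\,dy}{|x-y|^{d-2}} .
$$
The next lemma says that an isolated cluster is never cut by the boundary of a cell.

\begin{lemma}\label{isolated}
If $\e$ is small depending only on $d$, then the following holds. Whenever $R(x)>0$ and $g(x)\leq\e\kappa R(x)^2$, the ball $B_{4\e R(x)}(x)$ is contained in one cell.
\end{lemma}

\begin{proof}
1. After translating and rescaling $\rho$, we may assume $x=0$ and $R(x)=\kappa=1$. Then $\rho(B_1)=1$, and $\rho(B_L\setminus B_\e)\leq\e L^{d-2}$ for all $L$. In particular $1-\e\leq\rho(B_\e)\leq1$. Adding the ball $B_1$ does not improve the family, so
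$$
\int(1-|y|^2-\psi)_+\,\rho\leq\frac2{d+2}\leq\frac25 .
$$
For small $\e$ this forces $q_i>1/2$ at some point of $B_\e$, for some $i$.

2. Call a ball of the family \emph{large} if it meets $B_{4\e}$ and its radius is at least $1/4$. The ball $i$ is large. If the ball $j$ is large, then $\Omega_j\subset B_{3r_j}$, and by \eqref{opt}
$$
\rho(\Omega_j\setminus B_\e)\leq\e(3r_j)^{d-2}\leq C\e\,\rho(\Omega_j).
$$
Hence $r_j^d=\rho(\Omega_j)\leq2$, and the barycenter satisfies $|z_j|\leq C\e$. By the second part of \eqref{opt}, $i$ is the only large ball when $\e$ is small. On $B_{4\e}$ we then have $q_i\geq\frac12-C\e^2>\frac1{16}\geq q_j$ for all $j\neq i$.
\end{proof}

We can now compare the two motions.

\begin{lemma}\label{mismatch}
If $\kappa_0$ is small depending only on $d$, then $\displaystyle\iint(Z\cdot e-\xi_e)^2\,d\mu\,de\leq\frac Ch\,\cS$.
\end{lemma}

\begin{proof}
1. Take $\kappa_0<\min(|B_1|,\theta(\e/2)^d)$. If $L=|x-y|\geq\e R(x)$, then by the definition of $R(x)$,
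$$
h\,\big|\{\rho>h\}\cap B_{2L}(x)\big|\leq\rho(B_{2L/\e}(x))\leq\kappa(2L/\e)^d\leq h\theta L^d .
$$
So $(x,y)\in E_h$, and Lemma \ref{resolved} gives $\int\rho g\leq C\cS$.

2. Let $N_e$ be the set of those $X$ whose chord $I_e(X)$ is not contained in one cell. We claim that
\begin{equation}\label{cut}
\int\!\!\int_{N_e}\ell_e^2\,d\mu\,de\leq\frac Ch\,\cS .
\end{equation}
Fix $X$. We may assume $\rho(x)>h$, and then $R(x)>0$. By \eqref{chord}, the directions with $\ell_e(X)\geq4\e R(x)$ contribute at most $Cg(x)/h$. If $g(x)\leq\e\kappa R(x)^2$, the other directions contribute nothing, by Lemma \ref{isolated}. If not, they contribute at most $16\e^2R(x)^2\leq Cg(x)/h$. Now \eqref{cut} follows from step 1.

3. Fix $e$. If $x$ lies outside the cells, then $X\in N_e$ and $|Z\cdot e-\xi_e|\leq\ell_e$, so this region is covered by \eqref{cut}. Let $\hat\Omega_i$ be the part of the subgraph over $\Omega_i$. Let $a_i=\mu(\hat\Omega_i)=\kappa r_i^d$, and let $\bar\xi_i$ be the mean of $\xi_e$ on $\hat\Omega_i$. Then
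\begin{equation}\label{split}
\int_{\hat\Omega_i}(z_i\cdot e-\xi_e)^2d\mu=a_i(\bar\xi_i-z_i\cdot e)^2+\frac1{2a_i}\iint_{\hat\Omega_i\times\hat\Omega_i}(\xi_e(X)-\xi_e(Y))^2\,d\mu\,d\mu .
\end{equation}
The set $\hat\Omega_i\setminus N_e$ is a union of whole chords, and $\xi_e-x\cdot e$ has mean zero on each of them. Since $z_i$ is the barycenter,
$$
a_i(\bar\xi_i-z_i\cdot e)=\int_{\hat\Omega_i\cap N_e}(\xi_e-x\cdot e)\,d\mu .
$$
So the first term on the right of \eqref{split} is at most $\int_{\hat\Omega_i\cap N_e}\ell_e^2\,d\mu$.

In the second term, consider first the pairs whose chords both have length at most $2r_i$. For them $(|x-y|+\ell_e(X)+\ell_e(Y))^d\leq6^da_i/\kappa$. Their contribution is thus at most $C/\kappa$ times the integral over $\hat\Omega_i\times\hat\Omega_i$ of the integrand of $\cS$. For any other pair we may assume $\ell_e(X)\geq\ell_e(Y)$ and $\ell_e(X)>2r_i$. Then $X\in N_e$ and $|\xi_e(X)-\xi_e(Y)|\leq2\ell_e(X)$. These pairs contribute at most $4\int_{\hat\Omega_i\cap N_e}\ell_e^2\,d\mu$. We conclude by summing in $i$, integrating in $e$ and using \eqref{cut}.
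\end{proof}

\subsection{The inequality along the flow}
\begin{proposition}\label{virial}
Let $m>2-2/d$ and let $\rho$ solve \eqref{pde}. For all $h>0$ and $0\leq t_1<t_2$,
\begin{multline}\label{main}
\cL_h(t_2)+c\int_{t_1}^{t_2}\!\!\iint_{E_h}\frac{\rho(x,t)\rho(y,t)}{|x-y|^{d-2}}\,dx\,dy\,dt\\
\leq\cL_h(t_1)+2d\int_{t_1}^{t_2}\!\!\int\min(\rho,h)^m\,dx\,dt+\frac Ch\big(\F(\rho(t_1))-\F(\rho(t_2))\big).
\end{multline}
\end{proposition}

\begin{proof}
By \eqref{opt}, the supremum in \eqref{Q} may be restricted to families with $r_i^d\leq A/\kappa$. The corresponding functions $\psi$ are uniformly bounded and uniformly Lipschitz, and
$$
\int\psi\,(\rho(t')-\rho(t))=\int_t^{t'}\!\!\int\rho v\cdot\nabla\psi .
$$
Hence $\cQ_h(\rho(t))$ is locally absolutely continuous. Let $t$ be a point where it is differentiable, which is also a Lebesgue point of $t\mapsto\rho v\in L^1(\R^d)$. Let $\psi$ be optimal at time $t$. The function $t'\mapsto\cQ_h(\rho(t'))-\int\psi\rho(t')$ has a minimum at $t'=t$, so $\frac d{dt}\cQ_h=\int\rho v\cdot\nabla\psi$. By \eqref{Z}, for almost every $t$,
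$$
\frac12\frac d{dt}\cL_h=\int\rho v\cdot Z=d\iint(v\cdot e)\,\xi_e\,d\mu\,de+d\iint(v\cdot e)(Z\cdot e-\xi_e)\,d\mu\,de .
$$
Lemmas \ref{steiner} and \ref{mismatch} bound the right hand side by
$$
d\int\min(\rho,h)^m-\frac{d}{2\sigma_d}\cS+C\sqrt{\D\cS/h}\ \leq\ d\int\min(\rho,h)^m-c\,\cS+\frac Ch\D .
$$
It remains to integrate in time and to use Lemma \ref{resolved} and (P1).
\end{proof}

\section{Convergence of general solutions}\label{sec:conv}
In this section we use Proposition \ref{virial} at a range of heights to show that mass does not escape.

\begin{proof}[Proof of Theorem \ref{thm1}(a)]
1. Let $\F_\infty=\lim_{t\to\infty}\F(\rho(t))$. By (P2) and (P5) it suffices to show that $\F_\infty\leq\F(\rho_A)$. Since $|\{\rho>h\}|\leq A/h$, the set $E_h$ contains all pairs with $|x-y|\geq C_0h^{-1/d}$, where $C_0=(A/\theta)^{1/d}$. We use \eqref{main}, and \eqref{LM} with $E=\emptyset$, to obtain
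\begin{multline}\label{crude}
M_2(t_2)+c\int_{t_1}^{t_2}\!\!\iint_{|x-y|\geq C_0h^{-1/d}}\frac{\rho(x,t)\rho(y,t)}{|x-y|^{d-2}}\\
\leq M_2(t_1)+C\Big(h^{-2/d}+(t_2-t_1)h^{m-1}+\frac{\F(\rho(t_1))-\F_\infty}h\Big).
\end{multline}

2. Let $\delta>0$. For large $R$, let $\Pi$ be the average of the measure $\rho(t)\otimes\rho(t)$ over $t\in[t_1,t_1+R^d]$. Choose $h=\alpha R^{-2}$. Since $m\geq d/2$, we have $R^dh^{m-1}\leq\alpha^{m-1}R^2$. Fix first $\alpha$ small and then any sufficiently large $t_1$. For all large $R$ and all $t_2\leq t_1+R^d$, the right hand side of \eqref{crude} is then at most $\delta R^2$. Put $L_1=C_0h^{-1/d}$. The two terms on the left of \eqref{crude} give, respectively,
$$
\Pi(|x-y|\geq R)\leq C\delta,\qquad\Pi(L_1\leq|x-y|\leq R)\leq C\delta .
$$

3. For $1\leq L\leq L_1$ we use \eqref{crude} again, now with the height $(C_0/L)^d$:
$$
\Pi(L\leq|x-y|\leq2L)\leq CL^{d-2}\Big(\frac{M_2(t_1)+L^d}{R^d}+L^{-d(m-1)}\Big).
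$$
Note that $d(m-1)>d-2$, and that $L_1^{2d-2}R^{-d}$ is a constant times $R^{-(d-2)^2/d}$. We sum over dyadic $L\in[L_0,L_1]$, where $L_0$ is large depending on $\delta$ but not on $t_1$. For large $R$ we obtain $\Pi(|x-y|\geq L_0)\leq C\delta$. As $t_1$ can be arbitrarily large, there are times $t_n\to\infty$ and points $y_n$ such that
$$
\int_{|x-y_n|\geq L_0}\rho(x,t_n)\,dx\leq C\delta .
$$

4. By (P2), a subsequence of $\rho(y_n+\cdot,t_n+\cdot)$ converges locally uniformly on $\R^d\times[0,1]$. The gradients of the potentials converge as well, since the densities are bounded in $L^1\cap L^\infty$. Because $\int_{t_n}^{t_n+1}\D\,dt\to0$, the flux $\rho v$ tends to zero in $L^2$. The limit is therefore independent of time and satisfies $\nabla\rho^m=\rho\nabla u$. By (P4) it is a translate of $\rho_a$, with $A-C\delta\leq a\leq A$. The mass outside $B_{L_0}(y_n)$ contributes at most $C\delta$ to $\int\rho^m$, and Fatou's lemma applies to $\int\rho u$. Hence $\F_\infty\leq\F(\rho_a)+C\delta$. Now let $\delta\to0$.
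\end{proof}

\begin{remark}\label{rem}\rm
The condition $m\geq d/2$ is used only in step 2. Clusters at distance $R$ need a time $R^d$ to meet. Over this time the pressure of the dilute part is harmless if $R^dh^{m-1}\lesssim R^2$, and the energy term is harmless if $h^{-1}\lesssim R^2$. These two conditions are compatible exactly when $m\geq d/2$.
\end{remark}

\section{Rate of convergence}\label{sec:rate}
In this section we first relate the excess energy to the dissipation near $\rho_A$, for all $m>2-2/d$. We then combine this with Proposition \ref{virial}. Let
$$
\pi(r)=\iint_{|x-x'|\geq r}\rho(x)\rho(x')\,dx\,dx' .
$$

\subsection{Energy and dissipation near the stationary solution}
\begin{proposition}\label{local}
Let $m>2-2/d$ and $L\geq2R_A$. There are $\delta,C>0$, depending on $d,m,A,L$, with the following property. If $\rho$ is admissible and $\inf_y\|\rho-\rho_A(\cdot-y)\|_\infty\leq\delta$, then for some $y\in\R^d$,
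\begin{gather}
\|\rho-\rho_A(\cdot-y)\|_1^2+\int_{|x-y|>2R_A}\rho\leq C\eta,\label{stab}\\
\eta\leq C\big(\D+\pi(L)\big).\label{PL}
\end{gather}
For \eqref{stab} the conditions $\rho^m\in H^1$ and $\D<\infty$ are not needed.
\end{proposition}

We need some notation. Put $\beta=1/(m-1)$, $P(s)=(\frac{m-1}ms_+)^\beta$ and $U_A=u_A-k_A$, so that $\rho_A=P(U_A)$. Let $B'=B_{R_A/2}$. Let $\mathcal H$ be the Hilbert space of functions $\varphi=\varphi_0+k$ with $\varphi_0\in\dot H^1(\R^d)$ and $k\in\R$, with norm $\|\varphi\|^2=\|\nabla\varphi_0\|_2^2+k^2$. For a weight $W$ supported in $B_{2R_A}$, the one-dimensional Sobolev inequality on rays gives
\begin{equation}\label{ray}
\int|W|\varphi^2\leq C[W]\,\|\varphi\|^2,\qquad\hbox{where }[W]=\sup_{B'}|W|+\sup_{|e|=1}\int_{R_A/2}^{2R_A}|W(re)|\,dr .
\end{equation}
Since $\beta>0$ and $\partial_rU_A<0$, the weight $W_A=P'(U_A)$ satisfies $[W_A]<\infty$. The following nondegeneracy statement is proved in the appendix. For $m\leq2$ it is essentially contained in \cite{clls}.

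\begin{lemma}\label{nondeg}
Let $\mathfrak a(\omega,\varphi)=\int\nabla\omega\cdot\nabla\varphi-\int W_A\omega\varphi$. If $\omega\in\mathcal H$ is orthogonal to $\partial_1u_A,\dots,\partial_du_A$, then $\|\omega\|\leq C\sup_{\|\varphi\|=1}|\mathfrak a(\omega,\varphi)|$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{local}]
1. Since the masses agree, $\rho$ is close to a translate of $\rho_A$ in $L^1$ as well as in $L^\infty$. Choose $y$ to minimize $\|\nabla u-\nabla u_A(\cdot-y)\|_2$, and translate so that $y=0$. Then $w=u-u_A$ is orthogonal in $\mathcal H$ to each $\partial_ju_A$, and $\|\rho-\rho_A\|_\infty+\|w\|_{C^1}$ is small when $\delta$ is. In particular $\partial_ru\leq-c$ on $B_{2L}\setminus B'$. For a small constant $k$, set
$$
\omega=w+k,\qquad U=U_A+\omega,\qquad\tilde\rho=P(U),\qquad f=p(\rho)-U,
$$
$$
\cB=\int_{\tilde\rho}^\rho(p(s)-U)\,ds=\frac{\rho^m}{m-1}-U\rho+\tilde\rho^m\geq0 .
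$$
We have $U\geq c$ on $B'$. Outside $B_{2R_A}$ we have $U\leq-c$, and so $\tilde\rho=0$ and $c\rho\leq\cB\leq C\rho$ there. Moreover
\begin{equation}\label{point}
\rho f^2\leq C(p(\rho)+|U|)\,\cB,\qquad(\rho-\tilde\rho)^2\leq C(p(\rho)+|U|)^{\beta-1}\cB .
\end{equation}
Indeed, by homogeneity it suffices to check these when $p(\rho)+|U|=1$. There $\cB$ has two zeros. Near $p(\rho)=U$ it is comparable to $f^2$, and near $\rho=0$, $U=-1$ it is comparable to $\rho$.

2. We claim that for all small $\delta$ and $k$,
\begin{equation}\label{omega}
\|\omega\|^2\leq C\int\cB .
\end{equation}
Write $\tilde\rho-\rho_A=W\omega$ with $W=\int_0^1P'(U_A+s\omega)\,ds$. Since $\partial_r(U_A+s\omega)\leq-c$ on $B_{2R_A}\setminus B'$ and $P'$ is locally integrable, $[W-W_A]\to0$ as $\|\omega\|_{C^1}\to0$. For the same reason $[(1+|U|^{\beta-1})\chi_{B_{2R_A}}]\leq C$. As $-\Delta\omega=\rho-\rho_A$ has integral zero,
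$$
\mathfrak a(\omega,\varphi)=\int(\rho-\tilde\rho)\varphi+\int(W-W_A)\omega\varphi\qquad\hbox{for }\varphi\in\mathcal H .
$$
The first integral is at most $C(\int\cB)^{1/2}\|\varphi\|$. In $B_{2R_A}$ this follows from \eqref{point} and \eqref{ray}. Outside $B_{2R_A}$ it follows from the Sobolev inequality, because the $L^1$ and $L^{2d/(d+2)}$ norms of $\rho$ there are at most $C(\int\cB)^{1/2}$. The second integral is $o(1)\|\omega\|\|\varphi\|$ by \eqref{ray}. So Lemma \ref{nondeg} gives \eqref{omega}.

3. Choose $k$ such that $\int\tilde\rho=A$; this $k$ is small. Since the Newtonian kernel is positive definite, $\F(\rho_A)\leq\F(\tilde\rho)\leq\F(\rho)-\int\cB$. Thus $\int\cB\leq\eta$, which bounds the mass outside $B_{2R_A}$. By \eqref{point} and \eqref{omega},
$$
\|\rho-\rho_A\|_1\leq\|\rho-\tilde\rho\|_1+\int W|\omega|\leq C\sqrt\eta .
$$
This proves \eqref{stab}.

4. Let $\cB_A$ be defined like $\cB$, with $U_A$ in place of $U$. Expanding the energy gives $\eta=\int\cB_A-\frac12\|\nabla w\|_2^2$. The function $P^m$ is convex with derivative $P$, so
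$$
\int\cB_A-\int\cB\leq\int\omega(\rho-\rho_A)=\|\nabla w\|_2^2 .
$$
By \eqref{omega}, $\eta\leq C\int\cB$ for every small $k$.

5. Now choose $k$ such that $f$ has mean zero on $B'$; again $k$ is small. On $B'$ we have $\rho\geq c$ and $\nabla f=-v$, so $\int_{B'}f^2\leq C\D$ by the Poincar\'e inequality. Let
$$
H=\int_{\tilde\rho}^\rho(p(s)-U)\,ms^{m-1}ds\geq0 .
$$
This is a $C^1$ function of $(\rho^m,U)$, and $H+\cB\leq Cf^2$ on $B'$. Using $\nabla\rho^m=\rho\nabla u-\rho v$, we find
$$
\nabla H=f\nabla\rho^m-(\rho^m-\tilde\rho^m)\nabla u=\cB\,\nabla u-f\rho v .
$$
The field $b=x/\max(|x|,R_A/2)^d$ points outward and is divergence free outside $B'$. From $\int_{B_{2L}}\nabla\cdot(Hb)\geq0$ and $\partial_ru\leq-c$ we obtain
$$
\int_{B_{2L}}\cB\leq C\int_{B'}(H+\cB)+C\int_{B_{2L}}\rho|f||v|\leq C\D+C\Big(\D\int_{B_{2L}}\cB\Big)^{1/2},
$$
where we used \eqref{point}. Hence $\int_{B_{2L}}\cB\leq C\D$. Finally $\int_{|x|>2L}\cB\leq C\int_{|x|>2L}\rho\leq C\pi(L)$, since $\rho(B_{2R_A})\geq A/2$. Together with step 4 this gives \eqref{PL}.
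\end{proof}

The point $y$ can be located when the second moment is bounded. Suppose that $\rho$ has center of mass $0$, that $M_2\le M$, and that $\eta$ is small. Then $|y|\leq C$, and $Ay=\int x(\rho_A(\cdot-y)-\rho)$. By \eqref{stab} and the Cauchy-Schwarz inequality, $|y|\leq C\sqrt\eta$. Since $\nabla\rho_A\in L^1$, it follows that
\begin{equation}\label{center}
\|\rho-\rho_A\|_1\leq C(M)\sqrt\eta .
\end{equation}

\subsection{Boundedness of the second moment}
\begin{proof}[Proof of Theorem \ref{thm1}(b)]
1. We may assume $x_0=0$. By part (a), Proposition \ref{local} applies at large times, for any fixed $L$. Let $\eta_n=2^{-n}$. For $n\geq n_0$, with $n_0$ large, let $t_n$ be the first time at which $\eta=\eta_n$. Below, constants do not depend on $n_0$. By \eqref{stab}, and by \eqref{LM} with $E=B_{2R_A}(y)$, we have on $[t_n,t_{n+1}]$, for all $h>0$,
\begin{gather}
|\{\rho>h\}|\leq C_1(1+\eta_n/h),\qquad\int\min(\rho,h)^m\leq C(h^m+\eta_nh^{m-1}),\label{a1}\\
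M_2\leq\cL_h+C_2+C\eta_nh^{-2/d}.\label{a2}
\end{gather}
Fix $L_0\geq2R_A$ with $\theta L_0^d\geq2C_1$. By \eqref{a1}, $E_h$ contains all pairs at distance at least $r$, provided that $r\geq L_0$ and $h\geq\eta_n(L_0/r)^d$.

Let $M=2(M_2(t_{n_0})+C_2)+1$. Let $T^*\le\infty$ be maximal such that $M_2\leq M$ on $[t_{n_0},T^*)$. Let $\tau_n$ be the length of $J_n=[t_n,t_{n+1}]\cap[0,T^*)$, and put $R_n=K(M/\eta_n)^{1/2}$. On $J_n$ we have $\pi(R_n)\leq2A\eta_n/K^2$. We fix $K\geq1$ so large that \eqref{PL} gives
\begin{equation}\label{a3}
\eta_n\leq C\big(\D+\pi(L_0)-\pi(R_n)\big)\qquad\hbox{almost everywhere on }J_n .
\end{equation}
Note that $R_n^{-2}\leq\eta_n$ and $M\leq\eta_nR_n^2= K^2M$.

2. We claim that $\tau_n\leq CR_n^d$. Since $m>d/2$, we can fix $b$ with $d/m<b<2$. For $r=2^jL_0\leq R_n$, take $h=\eta_n(L_0/r)^d+R_n^{-b}$. Then
$$
\frac{\eta_n}h\leq\eta_nR_n^2,\qquad h^m+\eta_nh^{m-1}\leq C\eta_n\big(\eta_n^{m-1}r^{-d(m-1)}+R_n^{2-bm}\big).
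$$
So \eqref{main} and \eqref{a1} yield
$$
\int_{J_n}(\pi(r)-\pi(2r))\,dt\leq Cr^{d-2}\eta_n\Big(R_n^2+\tau_n\big(\eta_n^{m-1}r^{-d(m-1)}+R_n^{2-bm}\big)\Big).
$$
We sum over $r$ and use \eqref{a3}, together with $\int_{J_n}\D\leq\eta_n$. This gives
$$
\tau_n\leq CR_n^d+C\tau_n\big(\eta_n^{m-1}+R_n^{d-bm}\big).
$$
As $R_n\geq2^{n/2}$, the last term can be absorbed when $n_0$ is large.

3. Now take $h_n=R_n^{-b}$, and let $\gamma=\min(bm-d,2-b)>0$. By \eqref{main}, \eqref{a1} and step 2, for $t\in J_n$,
$$
\cL_{h_n}(t)-\cL_{h_n}(t_n)\leq C\tau_n\eta_nR_n^{2-bm}+C\eta_nR_n^b\leq CM2^{-n\gamma/2}.
$$
The quantity $\eta_nh_n^{-2/d}\leq\eta_nR_n^b$ obeys the same bound. Since $\cL_{h_{n+1}}\leq\cL_{h_n}\leq M_2$, summing in $n$ and using \eqref{a2} gives
$$
M_2(t)\leq M_2(t_{n_0})+C_2+CM2^{-n_0\gamma/2}\leq\tfrac34M\qquad\hbox{on }\textstyle\bigcup_nJ_n,
$$
if $n_0$ is large. If the times $t_n$ have a finite limit, the solution is stationary from then on. In all cases $T^*=\infty$ by continuity.

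4. Step 2 now gives $t_{n+1}\leq C2^{nd/2}$, with $C$ depending on $\rho_0$. This means $\eta\leq Ct^{-2/d}$. The $L^1$ rate follows from \eqref{center}, and uniform convergence follows from (P2).
\end{proof}

\section{Compactly supported solutions}\label{sec:compact}
In this section we prove Theorems \ref{thm2} and \ref{thm3}. We assume $x_0=0$. We begin with a criterion for the support to stay bounded, valid for all $m>2-2/d$.

\begin{lemma}\label{trap}
Suppose that $\rho(1)$ is supported in $B_L$, and that for $1\leq t\leq T$ the density $\rho(t)$ is supported in $B_{3L}$ and has mass at least $A/2$ in $B_{L/2}$. For $s\geq L$ let
$$
\phi(s)=\sup_{1\leq t\leq T}\int_{|x|>s}\rho,\qquad\Lambda(s)=\sup_{1\leq t\leq T,\ |x|>s}\rho^{m-1}.
$$
Then, with positive constants depending only on $d,m,A,\|\rho_0\|_\infty$:
\begin{itemize}
\item[(a)] $\phi(s+l)\leq CL^dl^{-2}\Lambda(s)\phi(s)$ for all $l>0$;
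\item[(b)] if $\phi(3L/2)^\gamma\leq cL^{2-d}$, then $\phi(2L)=0$.
\end{itemize}
\end{lemma}

\begin{proof}
The function $\Psi=(|x|-s)_+^2$ is convex, and $\Delta\Psi\leq2d\chi_{\{|x|>s\}}$. We have
$$
\frac d{dt}\int\Psi\rho=\int\rho^m\Delta\Psi-\frac1{2\sigma_d}\iint\frac{(\nabla\Psi(x)-\nabla\Psi(y))\cdot(x-y)}{|x-y|^d}\rho(x)\rho(y).
$$
The last numerator is nonnegative, and it is at least $\Psi(x)$ when $y\in B_{L/2}$. Hence
$$
\frac d{dt}\int\Psi\rho\leq2d\Lambda(s)\phi(s)-cL^{-d}\int\Psi\rho .
$$
Since $\int\Psi\rho=0$ at $t=1$, we get $\int\Psi\rho\leq CL^d\Lambda(s)\phi(s)$, and (a) follows.

By the uniform H\"older continuity, $\Lambda(s)\leq C\phi(s)^\gamma$ for some $\gamma>0$. So $\phi(s+l)\leq CL^dl^{-2}\phi(s)^{1+\gamma}$. Stampacchia's iteration lemma \cite[Lemme 4.1]{st} then gives $\phi(s+l)=0$ for $l^2=C'L^d\phi(s)^\gamma$. Taking $s=3L/2$ proves (b).
\end{proof}

The lemma is used through a continuation argument. Suppose that, for every $T$ such that the support lies in $B_{3L}$ on $[1,T]$, the other hypotheses and the condition in (b) hold. Then the support lies in $\bar B_{2L}$ on $[1,T]$, and by (P3) we may increase $T$ by a fixed amount. So the support stays in $\bar B_{2L}$ for all $t\geq1$.

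In dimension three, a bound on the second moment makes the pressure at distance $R$ much smaller than the potential $1/R$.

\begin{lemma}\label{decay}
Under the assumptions of Theorem \ref{thm2}, $\rho(x,t)^{m-1}\leq C(1+|x|)^{-4/3}$ for all $x$ and $t$.
\end{lemma}

\begin{proof}
1. By Theorem \ref{thm1}(b), $M_2\leq M$ for all times. We allow constants to depend on $M$. Fix $T<\infty$, and let $K$ be the supremum of $(1+|x|)^{4/3}\rho^{m-1}$ on $\R^3\times(0,T]$. It is finite by (P3). We must bound $K$ independently of $T$, so we may assume that it is large. Choose $(x_1,t_1)$ where the value is at least $K/2$, and put
$$
R=1+|x_1|,\qquad h=\rho(x_1,t_1),\qquad r=h^{(m-2)/2}.
$$
Since $\rho$ is bounded, $R$ is large, and $\rho_0=0$ on $B=B_{R/2}(x_1)$. Extending $\rho$ by zero to $t<0$, we have a solution in $B\times(-\infty,t_1]$ with $\rho\leq Ch$ and $\rho(B)\leq CR^{-2}$.

2. Both $hr$ and $hr^3$ are powers of $h^{m-1}\geq\frac K2R^{-4/3}$. The exponents are $\frac m{2(m-1)}$ and $\frac{3m-4}{2(m-1)}$, and they lie in $(\frac12,\frac32)$ because $m>3/2$. Hence
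$$
hr\geq R^{-2},\qquad hr^3\geq(K/2)^{1/2}R^{-2}.
$$
Similarly $r\leq CR^{2/3}$. We split the convolution defining $\nabla u$ into the parts over $B_{2r}(x_1)$, the rest of $B$, and the complement of $B$. This gives, on $B_r(x_1)$,
$$
|\nabla u|\leq C\big(hr+R^{-2}r^{-2}+R^{-2}\big)\leq Chr .
$$

3. The function $f(x,t)=h^{-1}\rho(x_1+rx,t_1+t/h)$ therefore satisfies the hypotheses of (P2), with bounds independent of $K$ and $T$. As $f(0,0)=1$, at time $t_1$ we obtain
$$
CR^{-2}\geq\rho(B_r(x_1))\geq chr^3\geq cK^{1/2}R^{-2}.
$$
Thus $K\leq C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
1. Let $L$ be large. Then $\rho(1)$ is supported in $B_L$, and $\rho(B_{L/2})\geq A/2$ at all times because $M_2$ is bounded. Suppose the support lies in $B_{3L}$ on $[1,T]$. Lemmas \ref{trap}(a) and \ref{decay} give
$$
\phi(s+l)\leq CL^{5/3}l^{-2}\phi(s)\qquad\hbox{for }s\geq L .
$$
So $\phi$ is at least halved on every step of length $C'L^{5/6}$, and $\phi(3L/2)\leq2A\,2^{-cL^{1/6}}$. For large $L$, independent of $T$, this implies the condition in Lemma \ref{trap}(b). The continuation argument proves (a).

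2. Now $\pi(5L)=0$ for $t\geq1$. By \eqref{PL}, $\eta\leq C\D$ at almost all large times, and so $\eta$ decays exponentially by (P1). Then \eqref{center} gives exponential convergence in $L^1$, and interpolation with the H\"older bound gives it in $L^\infty$. For densities supported in a fixed ball, the $q$-th power of the $q$-Wasserstein distance is at most a constant times the $L^1$ distance. This proves (b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
By (P3) we can fix $L\geq10R_A$, depending only on $d,m,A,K$, such that $\rho(1)$ is supported in $B_L$. By (P2) and (P5), if $\eta_0$ is small, then Proposition \ref{local} applies for $t\geq1$ with $5L$ in place of $L$. In particular the mass outside $B_{2R_A}(y)$ is at most $C\eta_0$, where $y=y(t)$. As long as the support lies in $B_{3L}$, conservation of the center of mass gives
$$
A|y|\leq\int|x-y|\rho\leq2R_AA+CL\eta_0 ,
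$$
so $|y|\leq3R_A$ for small $\eta_0$. The mass outside $B_{L/2}$ is then at most $C\eta_0$, and Lemma \ref{trap}(b) applies once $\eta_0$ is small. Hence the support stays in $\bar B_{2L}$. We conclude as in step 2 of the previous proof.
\end{proof}

\appendix
\section{Appendix}
\subsection{Proof of Lemma \ref{cells}}
1. We have $\int\psi\rho\leq A\sup_ir_i^2$ and $\cQ_h\geq0$. So $\sum r_i^{d+2}$ is bounded along a maximizing sequence. Order the radii decreasingly; then $r_i\leq Ci^{-1/(d+2)}$. Along a diagonal subsequence each radius converges, and each center either converges or tends to infinity. In the latter case we discard the ball. The functions $\psi$ are bounded and converge locally uniformly to the function of the limit family. By dominated convergence and Fatou's lemma, this family is a maximizer. It contains no repeated balls, so its cells cover $\{\psi>0\}$ up to a null set.

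2. For any family of balls and any disjoint Borel sets $E_i$,
$$
\cQ_h\geq\sum_i\Big(\int_{E_i}q_i\rho-\frac{2\kappa}{d+2}r_i^{d+2}\Big),
$$
with equality for a maximizer and its cells. For fixed $E_i$ of mass $a_i$, the $i$-th term is largest exactly when $\kappa r_i^d=a_i$ and, if $a_i>0$, $z_i$ is the barycenter. This proves these two properties of a maximizer. It also shows that
\begin{equation}\label{primal}
\cL_h=M_2-\min_{\{E_i\}}\Big\{\sum_i\int_{E_i}|x-z_i|^2\rho+\frac d{d+2}\kappa^{-2/d}\Big(A^{1+2/d}-\sum_ia_i^{1+2/d}\Big)\Big\},
\end{equation}
where $z_i$ is the barycenter on $E_i$, and that the cells attain the minimum. Both terms in the braces are nonnegative. Hence $\cL_h\leq M_2$, and $\cL_h$ is nondecreasing in $h$. Testing \eqref{primal} with the single set $E$ gives \eqref{LM}, and the choice $E=\R^d$, $y=0$ gives $\cL_h\geq0$.

3. Merge two cells with $a_i\geq a_j$. The first term in the braces increases by at most $a_j|z_i-z_j|^2$. Since
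$$
(a_i+a_j)^{1+2/d}-a_i^{1+2/d}-a_j^{1+2/d}\geq\tfrac2da_i^{2/d}a_j,
$$
the second term decreases by at least $\frac2{d+2}r_i^2a_j$. Minimality now gives the second part of \eqref{opt}. \hfill$\Box$

\subsection{Proof of Lemma \ref{nondeg}}
1. The weight $W_A$ is a limit of bounded weights in the norm $[\,\cdot\,]$. By \eqref{ray} and the Rellich theorem, $\mathfrak a$ is represented on $\mathcal H$ by a compact perturbation of the identity. It is therefore enough to show that its kernel is spanned by the functions $\partial_ju_A$. An element $\omega$ of the kernel satisfies
$$
-\Delta\omega=W_A\omega,\qquad\int W_A\omega=0 .
$$
We may treat each spherical harmonic separately.

2. Let $\omega$ be radial. In $B_{R_A}$ the weight $W_A$ is smooth, so the regular radial solutions form a one-dimensional space. It is spanned by $\omega_0=2U_A+(\beta-1)x\cdot\nabla U_A$, which comes from the scaling symmetry $U\mapsto\lambda^2U(\lambda^{\beta-1}x)$ of the equation $-\Delta U=P(U)$. We have
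$$
\int W_A\omega_0=\int\big(2\beta\rho_A+(\beta-1)x\cdot\nabla\rho_A\big)=(d-(d-2)\beta)A,
$$
and this is positive because $m>2-2/d$. So $\omega=0$ in $B_{R_A}$. Then $\omega$ is harmonic in $\R^d$, and thus vanishes.

3. Let $\omega=f(r)Y_l$, where $Y_l$ is a normalized spherical harmonic of degree $l\geq1$. The function $\chi=-\partial_ru_A$ is positive for $r>0$ and solves the radial equation with $l=1$. The ground state substitution gives
$$
0=\mathfrak a(\omega,\omega)\geq\int_0^\infty\Big(\chi^2\big((f/\chi)'\big)^2+\frac{l(l+d-2)-(d-1)}{r^2}f^2\Big)r^{d-1}dr .
$$
Here equality holds for $f\in C_c^\infty(0,\infty)$, and the general case follows by density and Fatou's lemma. Hence $f=0$ if $l\geq2$, and $f$ is a multiple of $\chi$ if $l=1$. \hfill$\Box$

\end{document}
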